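\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{proof}
{\par\addvspace{0.3cm}\noindent{\rm Proof. }}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.25cm}}
\newenvironment{proofof}[1]
{\par\addvspace{0.3cm}\noindent{\rm Proof of #1. }}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.25cm}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\tr}{\mathrm{tr}\,}
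\newcommand{\osc}{\mathrm{osc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dett}{{\det}_3}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\iy}{\infty}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Asymptotic formulas for Toeplitz and symmetric Toeplitz + Hankel
determinants with infinitely many singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Fisher-Hartwig formula for Toeplitz and symmetric
Toeplitz + Hankel determinants whose generating function $e^f$ may have
infinitely many zeros, poles and jumps and a rough regular part. Subject to
bounds on the jumps, the result applies to every $f$ of bounded
$q$-variation with $q<3$. It contains the sharp form of the strong Szeg\H{o}
theorem. The critical H\"older exponent turns out to be $1/3$, and we show
that neither this exponent nor the bounds on the jumps can be improved. The
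method also gives the asymptotics when any finite number of singularities
merge.
\end{abstract}


\section{Introduction}

The Laplace transform of a linear statistic $\sum_j f(\theta_j)$ of the
eigenangles of a random matrix from a classical compact group is a
determinant. For the unitary group it is the Toeplitz determinant
\[
D_n(a)=\det\big(a_{j-k}\big)_{j,k=0}^{n-1},\qquad a=e^f,
\]
where $a_k$ are the Fourier coefficients of $a$ on $\T=\R/2\pi\Z$. This is
the determinant of the compression $T_n(a)$ of multiplication by $a$ to
\[
V_n=\mathrm{span}\,\big\{e^{ikx}:\ k=-\tfrac{n-1}{2},-\tfrac{n-3}{2},
\dots,\tfrac{n-1}{2}\big\}.
\]
If $a$ is even, then $T_n(a)$ preserves the even and the odd functions, and
we denote the determinants of these two parts by $D_n^+(a)$ and $D_n^-(a)$.
They are the $N\times N$ symmetric Toeplitz + Hankel determinants
\begin{gather*}
D_{2N}^\pm(a)=\det(a_{j-k}\pm a_{j+k+1}),\\
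D_{2N-1}^+(a)=\tfrac12\det(a_{j-k}+a_{j+k}),\qquad
D_{2N+1}^-(a)=\det(a_{j-k}-a_{j+k+2}),
\end{gather*}
which belong to the orthogonal and symplectic groups.

The asymptotics as $n\to\iy$ are classical for two kinds of functions $f$.
The first is the Sobolev space $H^{1/2}$, where the strong Szeg\H{o} theorem
applies. The second consists of the smooth functions plus finitely many
translates of
\begin{equation}\label{f.ell}
\ell_{\al,\be}(x)=(\al+\be)\log(1-e^{ix})+(\al-\be)\log(1-e^{-ix}).
\end{equation}
Here the answer is the Fisher-Hartwig formula. Basor and Ehrhardt \cite{BE}
established its analogue for $D_{2N}^+$ in order to describe discontinuous
linear statistics. Many simple statistics are of neither kind. For instance,
we know of no asymptotic formula for a general monotone function $f$.

Our purpose is to prove one formula that contains both classical results,
and to find how far it extends. With infinitely many singularities the
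individual factors of the Fisher-Hartwig formula may diverge, so we keep the
terms which are linear and quadratic in $f$ in unexpanded form. Put
\[
Q_n(f)=\sum_{k=1}^\iy\min\{k,n\}f_kf_{-k},\qquad
\Lambda_n(f)=\sum_{|k|<n,\ n-k\ \mathrm{odd}}f_k,
\]
and define $R_n(f)$ and, for even $f$, $R_n^\pm(f)$ by
\begin{equation}\label{f.R}
D_n(e^f)=e^{nf_0+Q_n(f)}R_n(f),\qquad
D_n^\pm(e^f)=e^{\frac12(nf_0+Q_n(f)\pm\Lambda_n(f))}R_n^\pm(f).
\end{equation}
On the unitary group $nf_0$ is the mean and $2Q_n(f)$ is the variance of the
statistic. Thus $R_n$ measures the deviation from the Gaussian law. Let $G$
be the Barnes function, let $C_E$ be Euler's constant, and put
\begin{equation}\label{f.E}
E(\al,\be)=e^{-(1+C_E)(\al^2-\be^2)}\,
\frac{G(1+\al+\be)G(1+\al-\be)}{G(1+2\al)}.
\end{equation}

A typical case of the main result (Theorem \ref{t.main}) is the following.
Let
\[
f(x)=g(x)+\sum_{j=1}^\iy\ell_{\al_j,\be_j}(x-\theta_j),
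\]
where the $\theta_j$ are distinct, possibly dense, the complex parameters
are summable, and the complex-valued function $g$ satisfies
\begin{equation}\label{f.little}
\int_0^{2\pi}|g(x+t)-g(x)|^p\,dx=o(t)\quad\mbox{as }t\to+0
\end{equation}
for some $1<p\le3$. Suppose that for all $j$ and $k$,
\begin{equation}\label{f.par}
\Re\al_j>-\frac12,\qquad |\Re\be_j-\Re\be_k|<1,\qquad
|\Re\be_j|<\frac12+\frac1{2p}.
\end{equation}
Then
\begin{equation}\label{f.intro}
\lim_{n\to\iy}R_n(f)=\prod_{j=1}^\iy E(\al_j,\be_j),
\end{equation}
and there is a corresponding formula for $R_n^\pm$. Condition
\eqref{f.little} holds with $p=2$ for $g\in H^{1/2}$. It holds with $p=3$ for
H\"older functions of any order greater than $1/3$, for which $Q_n$ can grow
like a power of $n$. Summability of the parameters is not essential, and
\eqref{f.intro} also holds for functions of bounded $q$-variation, $q<3$.

None of the numerical bounds can be enlarged. The first two conditions in
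\eqref{f.par} are the familiar ones. We show that \eqref{f.intro} fails for a
H\"older function of order $1/3$, and that it fails for one jump with
$\frac12+\frac1{2p}<\be<1$ and a suitable $g$. In particular, the formula for
one jump is true with an arbitrary regular part in $H^{1/2}$ when
$|\Re\be|<3/4$, and false when $3/4<\be<1$.

Here is the plan of the paper. Section \ref{sec:2} reviews earlier work and
states the results we need from it. Section \ref{sec:3} introduces the
function classes and an identity which expresses the determinants through a
deformed sine kernel. In Section \ref{sec:4} we use this identity to prove
that $R_n$ and $R_n^\pm$ are locally bounded, uniformly in $n$, on an open
subset of a Besov space. This is the central estimate. Since these functions
are holomorphic, it also makes them equicontinuous.

In Section \ref{sec:5} we prove a localization theorem in which $f$ may
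depend on $n$. Section \ref{sec:6} combines the two theorems and gives the
main result and the asymptotics for merging singularities. In Section
\ref{sec:7} we specialize to functions of bounded variation, give the
counterexamples, and formulate a conjecture for rougher functions.


\section{Known results for determinants with singular generating functions}
\label{sec:2}

Write $f_\pm=\sum_{\pm k>0}f_ke^{ikx}$. The strong Szeg\H{o} theorem
\cite{Sz}, in the form proved by Johansson \cite{J}, states that
$R_n(f)\to1$ for complex $f\in H^{1/2}$. By a {\em Fisher-Hartwig exponent}
we mean a function
\begin{equation}\label{f.FH}
f(x)=g(x)+\sum_{j=1}^R\ell_{\al_j,\be_j}(x-\theta_j),\qquad g\in C^\iy(\T).
\end{equation}
If the $\theta_j$ are distinct, then
\begin{align*}
Q_n(f)={}&\sum_j(\al_j^2-\be_j^2)(\log n+1+C_E)+\sum_{k\ge1}kg_kg_{-k}\\
&-\sum_j\big((\al_j-\be_j)g_+(\theta_j)+(\al_j+\be_j)g_-(\theta_j)\big)\\
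&-\sum_{j\ne k}(\al_j+\be_j)(\al_k-\be_k)
\log(1-e^{i(\theta_k-\theta_j)})+o(1).
\end{align*}
For such $f$, therefore, \eqref{f.intro} is exactly the Fisher-Hartwig
formula. It was proved in increasing generality by Widom \cite{W}, Basor
\cite{B}, B\"ottcher and Silbermann \cite{BS}, and Ehrhardt \cite{E}. The
case of $D_{2N}^+$ with singularities away from $0$ and $\pi$ is the main
result of \cite{BE}. Deift, Its and Krasovsky \cite{DIK} treated all four
Toeplitz + Hankel determinants. They also proved the Basor-Tracy formula,
which replaces \eqref{f.intro} when the second condition in \eqref{f.par}
fails. In \cite{DIK2} they allow a finite degree of smoothness of $g$, which
depends on the parameters. For smooth $g$ these works include some parameters
outside \eqref{f.par}, and we do not treat those.

Two merging singularities were analyzed by Claeys and Krasovsky \cite{CK}.
For any fixed number of singularities with $\al_j\ge0$ and $\Re\be_j=0$, Fahs
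\cite{F} determined $D_n$ up to a bounded factor, uniformly in the positions.
See \cite{CGMY} for the orthogonal groups, and \cite{CMNN} for real root
singularities in the circular $\beta$-ensemble.

For continuous functions below $H^{1/2}$ there are formulas with regularized
determinants and correction terms built from Wiener-Hopf factors; see
\cite{BKS} and the references there. The normalization by $Q_n$ comes from
Duits and Johansson \cite{DJ}. The work closest to ours is that of Bradinoff
and Duits \cite{BD}, who consider $f_k=O(1/|k|)$ and write
\begin{equation}\label{f.cum}
\log D_n(e^{tf})=\sum_{m\ge1}C_m^{(n)}(f)t^m .
\end{equation}
If $f_\pm$ are bounded, which excludes Fisher-Hartwig singularities, they
show that $R_n(tf)$ is bounded above and below for small $t$. For a larger
class they prove $C_m^{(n)}(f)=O((cm)^m)$ for $m\ge3$, and they ask whether
this can be improved in general. Corollary \ref{c.bound}(b) gives a geometric
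bound without additional assumptions.

The only determinant asymptotics that enter our proofs are those for one pure
singularity. Put
\[
E^\pm(\al)=(2\pi)^{\al/2}\,2^{\pm\al-\al^2}\,
e^{\pm C_E\al/2-(1+C_E)\al^2/2}\,
\frac{G(1\mp\frac12)}{G(1\mp\frac12+\al)} .
\]

\begin{proposition}\label{p.pure}
Let $\Re\al>-1/2$ and $\be\in\C$. Then $R_n(\ell_{\al,\be})\to E(\al,\be)$,
and $R_n^\pm(\ell_{\al,0})\to E^\pm(\al)$ as $n\to\iy$ through the odd
integers.
\end{proposition}
\begin{proof}
The exact formulas of \cite{BS} and \cite{KS} are
\begin{align*}
D_n(e^{\ell_{\al,\be}})&=\prod_{j=1}^n
\frac{\Gamma(j)\Gamma(j+2\al)}{\Gamma(j+\al+\be)\Gamma(j+\al-\be)},\\
D^\pm_{2N\mp1}(e^{\ell_{\al,0}})&=4^{N\al}\prod_{j=1}^N
\frac{\Gamma(N+j\mp1)\Gamma(\al+j\mp\frac12)}
{\Gamma(j\mp\frac12)\Gamma(\al+N+j\mp1)} .
\end{align*}
By Stirling's formula for $G$, after division by $n^{\al^2-\be^2}$ and
$n^{(\al^2\mp\al)/2}$, respectively, they converge to
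\[
\frac{G(1+\al+\be)G(1+\al-\be)}{G(1+2\al)}\quad\mbox{and}\quad
2^{-\al^2\pm3\al/2}(2\pi)^{\al/2}
\frac{G(1\mp\frac12)}{G(1\mp\frac12+\al)} .
\]
Now use the above expansion of $Q_n$ and
$\Lambda_n(\ell_{\al,0})=-\al(\log\frac n2+C_E)+o(1)$ for odd $n$.
\end{proof}

We denote the Schatten classes by $\cC_q$. For $X$ of finite rank,
\[
\dett(I+X)=\det(I+X)\exp(-\tr X+\tfrac12\tr X^2).
\]
This function is bounded and Lipschitz on bounded subsets of $\cC_3$
\cite[Theorem~9.2]{Si}.


\section{Preliminary results for Besov classes and for reciprocals of
polynomials}
\label{sec:3}

Integrals over subsets of $\T$ and the norms $\|\cdot\|_q$ are taken with
respect to $dx/2\pi$, and we omit the differential. For $x\in\T$, $|x|$ is
the distance from $x$ to $0$. For an arc $I$, which may be all of $\T$, we
write $|I|$ for its length, $\av{f}_I$ for the mean of $f$ on $I$, and
$\osc_If=\sup_{x,y\in I}|f(x)-f(y)|$.

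For $1<p<\iy$ let $B_p$ be the Besov space $B^{1/p}_{p,\iy}$ of all $f\in
L^p(\T)$ with
\[
\|f\|_{B_p}=|f_0|+\sup_{t>0}\,t^{-1/p}\|f(\cdot+t)-f\|_p<\iy .
\]
It contains the functions \eqref{f.ell}. By the M.~Riesz theorem the maps
$f\mapsto f_\pm$ are bounded on $B_p$. Fix a real even $\varphi\in C^\iy(\R)$
which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. For
$\nu>0$ put
\[
S_\nu f(x)=\sum_k\varphi(k/\nu)f_ke^{ikx}=\int_\R\kappa(t)f(x-t/\nu)\,dt ,
\]
where $\kappa$ is a Schwartz function with integral $1$. The operators
$S_\nu$ commute with translations, are uniformly bounded on $L^p$, and
converge strongly to the identity. Hence
\begin{equation}\label{f.dist}
\limsup_{\nu\to\iy}\|f-S_\nu f\|_{B_p}\le
C\limsup_{t\to+0}\,t^{-1/p}\|f(\cdot+t)-f\|_p .
\end{equation}
In particular, the closure $B_p^0$ of the trigonometric polynomials in $B_p$
consists of the functions satisfying \eqref{f.little}.

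Let $\cI$ be a family of arcs of length $\lambda$ which covers each point at
most twice. Comparing the supremum of $|u|^q$ on an arc with its mean, we
get for smooth $u$ and $1<q\le3$
\begin{equation}\label{f.sup}
\sum_{I\in\cI}\sup_I|u|^q\le
C\big(\lambda^{-1}\|u\|_q^q+\|u\|_q^{q-1}\|u'\|_q\big).
\end{equation}

\begin{lemma}\label{l.besov}
Let $1<p\le3$ and $\|f\|_{B_p}\le1$. Let $\cI$ be as above, and assume in
{\rm(b)} and {\rm(c)} that $\nu\lambda\ge c>0$. Then, with $C$ depending only
on $p$ and $c$,
\begin{itemize}
\item[(a)] $\|(S_\nu f)'\|_q\le C\nu^{1-1/q}$ and
$\|S_{\nu'}f-S_\nu f\|_q\le C\nu^{-1/q}$ for $p\le q\le\iy$ and
$\nu\le\nu'\le2\nu$;
\item[(b)] $\big(\sum_{I\in\cI}(\osc_IS_\nu f)^3\big)^{1/3}
\le C\log(2+\nu\lambda)$;
\item[(c)] $\big(\sum_{I\in\cI}\av{|f-S_\nu f|^q}_I^{p/q}\big)^{1/p}\le Cq$
for $p\le q<\iy$.
\end{itemize}
In particular, $B_p$ is continuously embedded in $BMO$.
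\end{lemma}
\begin{proof}
For $q=p$, part (a) follows from the definition of the norm, because
$\int\kappa=1$ and $\int\kappa'=0$. For $q>p$ apply Nikolskii's inequality
for trigonometric polynomials.

For (b), write $S_\nu f$ as $S_{c/\lambda}f$ plus $O(\log(2+\nu\lambda))$
differences of the kind occurring in (a). By \eqref{f.sup}, (a) and
Bernstein's inequality, $\sum_I\sup_I|u|^3\le C$ if $u$ is one of these
differences or if $u=\lambda(S_{c/\lambda}f)'$.

For (c), put $u_j=S_{2^{j+1}\nu}f-S_{2^j\nu}f$ and divide each $I$ into $2^j$
equal arcs $I'$. Then
\[
\av{|u_j|^q}_I^{1/q}\le2^{-j/q}
\Big(\sum_{I'\subset I}\sup_{I'}|u_j|^p\Big)^{1/p}.
\]
By \eqref{f.sup} and (a), the $\ell^p$ norm of these numbers over $I\in\cI$
is at most $C2^{-j/q}$. Now sum over $j\ge0$. The embedding follows from (b)
and (c) for a single arc $I$ and $\nu=1/|I|$.
\end{proof}

We next define the sets on which the determinants will be estimated. Let
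$1<p\le3$, $1/p+1/p'=1$, $0<\delta\le1/2$ and $M\ge1$. By $\cU_p(\delta,M)$
we denote the set of all $f$ with $\|f\|_{B_p}\le M$ such that for every arc
$I$
\begin{itemize}
\item[(A)] $\big\langle\exp\big((1+\delta)\,\Re(f-\av f_I)\big)
\big\rangle_I\le M$;
\item[(B)] $\av{\omega_\nu^{p'}}_I^{1/p'}\av{\omega_\nu^{-p'}}_I^{1/p'}
\le M(\nu|I|)^{2/p-\delta}$ whenever $\nu|I|\ge1$, where
$\omega_\nu=\exp\big(S_\nu\,\Re(f_+-f_-)\big)$.
\end{itemize}
Condition (A) is the Muckenhoupt condition $A_\iy$ for $|e^f|$. Condition (B)
holds for all real $f$, since then $\omega_\nu=1$. Both conditions hold with
a suitable $M$ if $f_\pm$ are bounded.

\begin{lemma}\label{l.open}
There is $c_p>0$ such that $f\in\cU_p(\delta,M)$ and $\|g\|_{B_p}\le
c_p\delta$ imply $f+g\in\cU_p(\delta/2,M')$, where $M'$ depends only on $p$,
$\delta$ and $M$.
\end{lemma}
\begin{proof}
For (A), use H\"older's inequality with the exponents
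$(1+\delta)/(1+\delta/2)$ and $2(1+\delta)/\delta$, and apply the
John-Nirenberg inequality to $g$. By Lemma \ref{l.besov}(b), adding $g$
multiplies the left side of (B) by at most $(2+\nu|I|)^{C\|g\|_{B_p}}$.
\end{proof}

\begin{lemma}\label{l.FH}
Let $f$ be the function \eqref{f.FH}.
\begin{itemize}
\item[(a)] If the $\theta_j$ are distinct and \eqref{f.par} holds, then
$f\in\cU_p(\delta,M)$ for some $M$. Here $\delta$ depends only on $p$ and on
a lower bound for the margins in the inequalities \eqref{f.par}.
\item[(b)] If $\sum_j\max\{0,-\Re\al_j\}<1/2$ and $\sum_j|\Re\be_j|<1$, then
$f\in\cU_p(\delta,M)$ with some $p<3$, $\delta$ and $M$ which do not depend
on the $\theta_j$.
\end{itemize}
\end{lemma}
\begin{proof}
Up to a bounded function, $\Re(f_+-f_-)$ equals
$\sum_j2\Re\be_j\log|x-\theta_j|$. Moreover,
$S_\nu\log|x|=\log(|x|+1/\nu)+O(1)$. Hence on $I$ the function $\omega_\nu$
is comparable to a constant multiple of $\prod_j\rho_j^{2\Re\be_j}$, where
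\[
\rho_j(x)=\frac{|x-\theta_j|+1/\nu}{\dist(\theta_j,I)+|I|}\le2 .
\]
Let $b_\pm$ be the maximum of the numbers $\max\{0,\pm\Re\be_j\}$ in case
(a), and their sum in case (b). In case (a), all but at most one of the
$\rho_j(x)$ are bounded below at each point $x$. So in both cases
\[
\prod_j\rho_j^{\mp2\Re\be_j}\le C\max_j\rho_j^{-2b_\pm}.
\]
Put $d=\nu|I|$. For $s\ge0$ we have
$\av{\rho_j^{-s}}_I\le Cd^{\max\{0,s-1\}}\log(2d)$. Therefore the left side
of (B) is at most $Cd^{\,\tau}\log^2(2d)$, where
\[
\tau=\max\{0,2b_+-1/p'\}+\max\{0,2b_--1/p'\}.
\]
Now $\tau<2/p$ exactly when $b_\pm<\frac12+\frac1{2p}$ and $b_++b_-<1$. This
holds in case (a), and it holds in case (b) for $p$ close to $1$.

Similarly, $\exp\Re(f-\av f_I)$ is comparable on $I$ to
$\prod_j\rho_j^{2\Re\al_j}$ with $\nu=\iy$. For $0\le s<1$ the means
$\av{\rho_j^{-s}}_I$ are bounded, and (A) follows in the same way.
\end{proof}

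We turn to the determinant identity. That everything is explicit for the
reciprocal of a trigonometric polynomial goes back to Szeg\H{o} \cite{Sz}
and, in the complex case, to Baxter \cite{Bax}. We prove the version that we
need.

Let $A$ and $B$ be polynomials of degree at most $n$ which have no zeros in
the closed unit disk and satisfy $A(0)=B(0)=1$. Define $g=g_++g_-$ by
$e^{-g_+}=A(e^{ix})$ and $e^{-g_-}=B(e^{-ix})$. Put
$Q(g)=\sum_{k\ge1}kg_kg_{-k}$ and
\begin{equation}\label{f.K}
\psi=-i(g_+-g_-),\qquad
K(x,y)=\frac{\sin\frac12\big(n(x-y)+\psi(x)-\psi(y)\big)}
{\sin\frac12(x-y)} .
\end{equation}
Note that $K(x,x)=n+\psi'(x)$ and $\psi'=\sum_k|k|g_ke^{ikx}$. Given $h$ with
$e^h\in L^1(\T)$, put $v=e^h-1$. Let $X$ be the operator on $L^2(-\pi,\pi)$
with the kernel
\[
v(x)|v(x)|^{-1/2}K(x,y)|v(y)|^{1/2},
\]
which is understood to be zero where $v(x)=0$. If $g$ and $h$ are even, then
$\psi$ is odd and $X$ commutes with the flip $(Ju)(x)=u(-x)$. In this case
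put $X^\pm=X(I\pm J)/2$.

\begin{proposition}\label{p.id}
The operator $X$ has finite rank, and
\[
D_n(e^{g+h})=e^{Q(g)}\det(I+X).
\]
If $g$ and $h$ are even, then
\[
D_n^\pm(e^{g+h})=
e^{\frac12Q(g)\pm\frac14(g(0)-(-1)^ng(\pi))}\det(I+X^\pm).
\]
\end{proposition}
\begin{proof}
The kernel $k(x,y)=e^{-g(x)/2}K(x,y)e^{-g(y)/2}$ equals
\[
\frac{e^{in(x-y)/2}B(e^{-ix})A(e^{iy})-e^{-in(x-y)/2}A(e^{ix})B(e^{-iy})}
{2i\sin\frac12(x-y)} .
\]
The numerator vanishes for $x=y$, so $k$ belongs to $V_n$ in each variable.
The principal value operator with the kernel $1/(2i\sin\frac12(x-y))$
multiplies $e^{ijy}$, $j\in\Z+\frac12$, by $-\frac12\mathrm{sign}(j)$. For
$u\in V_n$, the function $e^{-iny/2}u(y)/B(e^{-iy})$ has only negative
frequencies, and $e^{iny/2}u(y)/A(e^{iy})$ has only positive ones. Hence each
of the two terms of $k$ contributes $u(x)/2$ to $\int k(x,\cdot)e^gu$. Thus
$T_n(e^g)$ is invertible and its inverse has the kernel $k$.

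Since $T_n(e^{g+h})=T_n(e^g)+T_n(e^gv)$, it follows that
$D_n(e^{g+h})=D_n(e^g)\det(I+X)$. In the even case we restrict to even or odd
functions and get $D_n^\pm(e^{g+h})=D_n^\pm(e^g)\det(I+X^\pm)$.

It remains to treat $h=0$. Replace $A(z)$ and $B(z)$ by $A(\varrho z)$ and
$B(\varrho z)$, $0\le\varrho\le1$, and denote $d/d\varrho$ by a dot. The
logarithmic derivative of $D_n(e^g)$ is
$\int\dot g\,(n+\psi')=\frac{d}{d\varrho}Q(g)$. That of $D_n^\pm(e^g)$ is
half of this plus $\pm\frac12\int\dot g(x)K(x,-x)$. In the even case $A=B$,
and with $z=e^{ix}$ the function
\[
\Phi(z)=\dot g\,e^{i(nx+\psi)}=
-z^n\left(\frac{\dot A(z)A(1/z)}{A(z)^2}+\frac{\dot A(1/z)}{A(z)}\right)
\]
is analytic in the closed disk. Therefore
\begin{align*}
\int\dot g(x)K(x,-x)&=\mathrm{p.v.}\,\frac1{2\pi i}
\oint\frac{2\Phi(z)\,dz}{z^2-1}\\
&=\tfrac12\big(\Phi(1)-\Phi(-1)\big)
=\tfrac12\big(\dot g(0)-(-1)^n\dot g(\pi)\big).
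\end{align*}
Integration over $\varrho$ gives both formulas.
\end{proof}


\section{A boundedness theorem for the normalized determinants}
\label{sec:4}

\begin{theorem}[Boundedness Theorem]\label{t.bound}
Let $1<p\le3$. There is a constant $C=C(p,\delta,M)$ such that
$|R_n(f)|\le C$ for all $n\ge1$ and all $f\in\cU_p(\delta,M)$. If $f$ is
real, then also $R_n(f)\ge1/C$. For even $f$ the same statements hold for
$R_n^\pm(f)$.
\end{theorem}

We will apply Proposition \ref{p.id} with a function $g$ which is close to
the low frequency part of $f$. A splitting into low and high frequencies,
together with regularized determinants, was used for the sine process by
Bufetov \cite{Bu}. In our setting the terms of first and second order are
those removed in \eqref{f.R}. Everything else can be estimated by absolute
values.

\begin{proofof}{Theorem \ref{t.bound}}
Constants may depend on $p$, $\delta$ and $M$ only. Since $R_n$ and $R_n^\pm$
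do not depend on $f_0$, we assume that $f_0=0$.

\medskip\noindent{\em Step 1: the choice of $g$.}
Let $L\ge2$, $f^\flat=S_{n/L}f$ and
$\Delta_\pm(x,t)=f^\flat_\pm(x)-f^\flat_\pm(x-t/n)$. Because
$S_nf^\flat_\pm=f^\flat_\pm$, we have
\begin{equation}\label{f.u}
u_\pm:=e^{f^\flat_\pm}S_n\big(e^{-f^\flat_\pm}\big)-1
=\int_\R\kappa(t)\big(e^{\Delta_\pm}-1-\Delta_\pm\big)\,dt .
\end{equation}
By Lemma \ref{l.besov}(a) and (b),
$|\Delta_\pm|\le C_0\min\{|t|/L,\log(2+|t|)\}$ with $C_0$ independent of
$L$. We can therefore fix $L=L(p,M)$ such that $|u_\pm|\le1/2$. Put
\[
r_\pm=-\log(1+u_\pm),\quad r=r_++r_-,\quad g=f^\flat+r,\quad h=f-g,\quad
v=e^h-1 .
\]
As a function of $e^{\pm ix}$, $u_\pm$ is analytic in the closed disk and
vanishes at the origin. By the maximum principle,
$e^{-g_\pm}=S_n(e^{-f^\flat_\pm})$ are polynomials of the kind required in
Proposition \ref{p.id}. If $f$ is even or real, then so are $g$ and $h$.

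For $j=0,1,2$ and $q\ge p$, Lemma \ref{l.besov}(a) and Bernstein's inequality
give $\|\partial_x^j\Delta_\pm(\cdot,t)\|_q\le C(1+|t|)n^{j-1/q}$. Moreover,
\[
n^{-j}\big|\partial_x^j(e^{\Delta_\pm}-1-\Delta_\pm)\big|\le
C(2+|t|)^{C_0}\sum_{l=0}^2|n^{-l}\partial_x^l\Delta_\pm|^2 .
\]
Inserting this in \eqref{f.u}, we obtain
\begin{equation}\label{f.r}
\|r_\pm^{(j)}\|_q\le Cn^{j-1/q},\qquad
j=0,1,2,\quad\min\{p,\tfrac32\}\le q\le\iy .
\end{equation}
In particular, $|\psi'|\le Cn$, $\|\psi'\|_3\le Cn^{2/3}$ and
$\|\psi''\|_3\le Cn^{5/3}$. The weight $\omega=|e^{i\psi}|$ is comparable to
the weight $\omega_n$ in (B), because $r_\pm$ and $S_nf_\pm-f^\flat_\pm$ are
bounded.

\medskip\noindent{\em Step 2: an exact formula.}
Let $K_0$ be the kernel \eqref{f.K} with $\psi=0$. Then
\[
Q_n(h)=\frac n2\int h^2-\frac12\iint h(x)h(y)K_0(x,y)^2 .
\]
Put $\check r=\sum_{|k|>n}(|k|-n)r_ke^{ikx}$. Since $g_k=r_k$ for $|k|>n$, a
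comparison of Fourier coefficients shows that
\[
Q(g)+\int\psi'h+Q_n(h)-Q_n(f)=\int\check r\,(\tfrac12r+h).
\]
Furthermore, $\int h=0$, $\tr X=\int(n+\psi')v$, and
$\Lambda_n(f^\flat)=\frac12(f^\flat(0)-(-1)^nf^\flat(\pi))$. Hence
Proposition \ref{p.id} can be rewritten as
\begin{equation}\label{f.exact}
\begin{split}
R_n(f)&=\dett(I+X)\,e^{Z_1+Z_2+Z_3},\\
R_n^\pm(f)&=\dett(I+X^\pm)\,e^{\frac12(Z_1+Z_2+Z_3\pm Z_4)},
\end{split}
\end{equation}
where
\begin{align*}
Z_1&=\int\check r\,(\tfrac12r+h),\\
Z_2&=\int\psi'(v-h)+n\int(v-h-\tfrac12h^2),\\
Z_3&=-\frac12\iint\big(v(x)v(y)K(x,y)^2-h(x)h(y)K_0(x,y)^2\big),\\
Z_4&=\tfrac12\big(r(0)-(-1)^nr(\pi)\big)-\int(r+h)\frac{\sin nx}{\sin x}
+\tr JX-\tfrac12\tr JX^2 .
\end{align*}
We have to bound $\|X\|_{\cC_3}$ and $Z_1,\dots,Z_4$.

\medskip\noindent{\em Step 3: estimates at the scale $1/n$.}
Choose the integer $s_0$ with $2n\le2^{s_0}<4n$, put $\lambda=2\pi/2^{s_0}$,
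and call the arcs $I_m=[m\lambda,(m+1)\lambda)$ {\em cells}. With
$q=3(1+\delta)/\delta$ put
\[
b_m=\av{|h|^q}_{I_m}^{1/q}+\sup_{I_m}|r| .
\]
Lemma \ref{l.besov}(c), \eqref{f.sup} and \eqref{f.r} give
\begin{equation}\label{f.b}
\sum_mb_m^p\le C,\qquad\sum_m\sup_{I_m}|\psi'/n|^3\le C .
\end{equation}
On $I_m$ we have $|g-\av f_{I_m}|\le C$. So (A) implies
$\av{e^{(1+\delta)\Re h}}_{I_m}\le C$. The remainder of order $j$ in the
Taylor series of $e^h$ is at most $|h|^j(1+e^{\Re h})$. By H\"older's
inequality,
\begin{equation}\label{f.cell}
\av{|h|+|v|}_{I_m}\le Cb_m,\quad\av{|v-h|}_{I_m}\le Cb_m^2,\quad
\av{|v-h-\tfrac12h^2|}_{I_m}\le Cb_m^3 .
\end{equation}
Since $p\le3$, \eqref{f.b} and \eqref{f.cell} give $|Z_2|\le C$.

The function $\min\{1,1/|\zeta|\}$ and its derivative belong to $L^2(\R)$, so
it is the Fourier transform of some $\kappa_1\in L^1(\R)$. With
$r^\sharp=-i(r_+'-r_-')$ we have
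\begin{equation}\label{f.check}
\check r(x)=r^\sharp(x)-\int_\R\kappa_1(t)r^\sharp(x-t/n)\,dt .
\end{equation}
Thus $\|\check r\|_{3/2}\le Cn^{1/3}$ by \eqref{f.r}. As
$\|r\|_3+\|h\|_3\le Cn^{-1/3}$, we get $|Z_1|\le C$. The first two terms of
$Z_4$ are bounded as well, because $\|\sin nx/\sin x\|_{3/2}\le Cn^{1/3}$.

\medskip\noindent{\em Step 4: the operator $X$ and the term $Z_3$.}
For $0\le s<s_0$ let $\cI_s$ be the family of arcs of length
$2^{s+1}\lambda$ centered at the multiples of $2^s\lambda$. Divide $\T^2$
into the sets
\[
H_0=\{|x-y|\le\lambda\},\qquad
H_s=\{2^{s-1}\lambda<|x-y|\le2^s\lambda\},\quad1\le s<s_0 .
\]
The set $H_s$ is covered by the squares $I\times I$, $I\in\cI_s$. For
$I\in\cI_s$ put $b(I)=(\sum_{I_m\subset I}b_m^p)^{1/p}$. Put
$\sigma(I)=\osc_I\psi$ if $s\ge1$ and $\sigma(I)=\sup_I|\psi'/n|$ if $s=0$.
By \eqref{f.b}, Lemma \ref{l.besov}(b), and \eqref{f.sup} applied to $r_\pm$,
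\begin{equation}\label{f.sums}
\sum_{I\in\cI_s}b(I)^3\le C,\qquad
\sum_{I\in\cI_s}\sigma(I)^3\le C(1+s)^3 .
\end{equation}

Let $W=\omega(x)/\omega(y)+\omega(y)/\omega(x)$. On $H_s\cap(I\times I)$ we
have
\begin{equation}\label{f.ker}
|K|^2\le C|I|^{-2}W,\qquad|K^2-K_0^2|\le C|I|^{-2}W\sigma(I).
\end{equation}
This follows from $|\sin z|\le\min\{1,|z|\}e^{|\mathrm{Im}\,z|}$, from
$|\psi'|\le Cn$, and from $\sin^2z-\sin^2w=\sin(z+w)\sin(z-w)$.

For a function $U\ge0$ put $[U]_I=(\sum_{I_m\subset I}\av U_{I_m}^p)^{1/p}$.
The weight $\omega$ is comparable to a constant on each cell. H\"older's
inequality for sums therefore gives
$\int_IU\omega^{\pm1}\le C\lambda2^{s/p'}[U]_I\av{\omega^{\pm p'}}_I^{1/p'}$.
From (B) we obtain
\begin{equation}\label{f.key}
\Big(\int_IU_1\,\omega\Big)\Big(\int_IU_2\,\omega^{-1}\Big)\le
C2^{-\delta s}|I|^2[U_1]_I[U_2]_I,\qquad I\in\cI_s .
\end{equation}

Let $X_s$ be the operator whose kernel is that of $X$ restricted to $H_s$. By
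\eqref{f.cell}, \eqref{f.ker} and \eqref{f.key}, its part in $I\times I$ has
Hilbert-Schmidt norm at most $C2^{-\delta s/2}b(I)$. With respect to the arcs
of length $2^s\lambda$, the operator $X_s$ is cyclically block tridiagonal.
The singular values of each of the three diagonals are those of its blocks.
Hence \eqref{f.sums} gives
\begin{equation}\label{f.Xs}
\|X_s\|_{\cC_3}\le C2^{-\delta s/2},\qquad\|X\|_{\cC_3}\le C .
\end{equation}
The same bounds hold for the operator $\widehat X$ whose kernel is the
absolute value of the kernel of $X$.

The integrand of $Z_3$ is bounded in absolute value by
\[
\big(|v-h|(x)\,|v|(y)+|h|(x)\,|v-h|(y)\big)|K|^2+|h(x)h(y)|\,|K^2-K_0^2| .
\]
By \eqref{f.cell} and \eqref{f.sums}--\eqref{f.key}, the contribution of
$H_s$ to $Z_3$ is at most
\begin{equation}\label{f.Z3}
C2^{-\delta s}\sum_{I\in\cI_s}\big(b(I)^3+b(I)^2\sigma(I)\big)
\le C(1+s)2^{-\delta s}.
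\end{equation}
This proves that $|R_n(f)|\le C$.

\medskip\noindent{\em Step 5: the traces involving $J$.}
Let $f$ be even, so that $\omega(-x)=1/\omega(x)$. Let $P_s$ be the union of
the two arcs in $\cI_s$ centered at $0$ and $\pi$. For these arcs and
$U_1=U_2=|v|$, the two factors in \eqref{f.key} are equal. Hence
\begin{equation}\label{f.sym}
(2^s\lambda)^{-1}\int_{P_s}|v|\,\omega^{\pm1}\le C2^{-\delta s/2}.
\end{equation}
We have $\tr JX=\int v(x)K(-x,x)$. If $(-x,x)\in H_s$, then $x\in P_s$ and
$|K(-x,x)|\le C(2^s\lambda)^{-1}(\omega+\omega^{-1})(x)$. These points
contribute at most $C2^{-\delta s/2}$.

Next, $\tr JX^2=\iint v(x)v(y)K(-x,y)K(y,x)$. The integrand is even in $y$,
so it suffices to integrate over $|x-y|\le|x+y|$. If in addition
$(-x,y)\in H_s$, then $x,y\in P_s$ and
\[
|K(-x,y)|\le C(2^s\lambda)^{-1}\sum_\pm\big(\omega(x)\omega(y)\big)^{\pm1/2}.
\]
Put $w_\pm=1_{P_s}(|v|\omega^{\pm1})^{1/2}$. By \eqref{f.Xs} and
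\eqref{f.sym}, this part of the integral is at most
\[
C(2^s\lambda)^{-1}\sum_\pm(\widehat Xw_\pm,w_\pm)\le C2^{-\delta s/2}.
\]
Summation over $s$ gives $|Z_4|\le C$, and thus $|R_n^\pm(f)|\le C$.

\medskip\noindent{\em Step 6: the lower bound.}
Let $f$ be real. Then the $Z_j$ are real. The kernel $K$ is real and
symmetric, and by the proof of Proposition \ref{p.id} it defines a
projection. A unit vector $u$ in its range satisfies
$|u(x)|^2\le K(x,x)\le Cn$, whence $\|u\|_3^2\le Cn^{1/3}$. Each nonzero
eigenvalue $\mu$ of $X$ or $X^\pm$ is an eigenvalue of the compression of $v$
to this range. If $u$ is a corresponding unit eigenvector, Jensen's
inequality gives
\[
1+\mu=\int e^h|u|^2\ge\exp\big(-\|h\|_3\|u\|_3^2\big)\ge1/C .
\]
Hence $\log(1+\mu)-\mu+\mu^2/2\ge-C|\mu|^3$. By Weyl's inequality,
$\sum|\mu|^3\le\|X\|_{\cC_3}^3$. The regularized determinants in
\eqref{f.exact} are therefore bounded below.
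\end{proofof}

\begin{corollary}\label{c.bound}
Let $1<p\le3$.
\begin{itemize}
\item[(a)] If $f\in\cU_p(\delta,M)$ and $\|g\|_{B_p}\le c_p\delta$, then
\[
|R_n(f+g)-R_n(f)|\le C(p,\delta,M)\,\|g\|_{B_p}\quad\mbox{for all }n.
\]
For even $f$ and $g$ the same holds for $R_n^\pm$.
\item[(b)] The coefficients in \eqref{f.cum} satisfy
$|C_m^{(n)}(f)|\le(C\|f\|_{B_p})^m$ for all $m\ge3$ and all $n$, with
$C=C(p)$. In particular, $|C_m^{(n)}(f)|\le(C\sup_k|kf_k|)^m$.
\item[(c)] Let $f(x)=u(x)+\int\log|e^{ix}-e^{i\theta}|\,d\mu(\theta)$, where
$\mu$ is a positive measure of mass at most $M$ and $u$ is a real function of
total variation at most $M$. Then $|\log R_n(f)|\le C(M)$. For even $f$ the
same holds for $R_n^\pm$.
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma \ref{l.open} and Theorem \ref{t.bound}, $R_n(f+tg)$ is holomorphic
and uniformly bounded in the disk $|t|\,\|g\|_{B_p}<c_p\delta$. So (a)
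follows from the Schwarz lemma.

We have $0\in\cU_p(\frac12,1)$ and $R_n(0)=1$. Hence (a) gives
$|\log R_n(tf)|\le1$ for $|t|\,\|f\|_{B_p}\le1/C$. The Taylor coefficients of
$\log R_n(tf)$ of order $m\ge3$ are the $C_m^{(n)}(f)$, and Cauchy's
estimates give (b). For the last claim in (b), Parseval's identity shows that
$\|f-f_0\|_{B_2}\le C\sup_k|kf_k|$.

In (c), $f$ is real and $\|f-f_0\|_{B_2}\le CM$. Moreover $f-\av f_I\le CM$
on every arc $I$, so that (A) holds.
\end{proof}

Part (c) contains the uniform estimates of \cite{F}. It puts no restriction
on the number of singularities.


\section{A localization theorem for varying generating functions}
\label{sec:5}

In this section the function $f=f^{(n)}$ depends on $n$, and $n$ runs through
any infinite set of positive integers. Let $c=c(n)\in\T$. We say that
$f^{(n)}$ {\em has the profile $F$ at $c$} if
\begin{equation}\label{f.prof}
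F_n(\xi):=f^{(n)}(c+\xi/n)-\av{f^{(n)}}_{[c,c+1/n]}\to F(\xi)
\quad\mbox{in }L^1_{\rm loc}(\R).
\end{equation}
Two sequences $c$ and $c'$ are {\em separated} if $n|c-c'|\to\iy$. We say
that $f^{(n)}$ is {\em concentrated at} $c_1,\dots,c_R$ if these sequences
are pairwise separated, $f^{(n)}$ has a profile at each of them, and it has
the profile $0$ at every sequence separated from all of them. Put
$\eps_n=(-1)^{n-1}$.

\begin{theorem}[Localization Theorem]\label{t.loc}
Fix $1<p<3$, $\delta$ and $M$. There are functionals $\cE$, $\cE^+$ and
$\cE^-$ of the profile, equal to $1$ at $F=0$, such that the following holds
for all sequences $f^{(n)}\in\cU_p(\delta,M)$.
\begin{itemize}
\item[(a)] If $f^{(n)}$ is concentrated at $c_1,\dots,c_R$ with the profiles
$F^1,\dots,F^R$, then
\[
R_n(f^{(n)})=\prod_{j=1}^R\cE(F^j)+o(1).
\]
\item[(b)] Let $f^{(n)}$ be even and concentrated at
$0,\pi,\pm c_1,\dots,\pm c_R$, with the profiles $F^0$, $F^\pi$ and $F^j$ at
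$0$, $\pi$ and $c_j$. Then
\[
R_n^\pm(f^{(n)})=\cE^\pm(F^0)\,\cE^{\pm\eps_n}(F^\pi)
\prod_{j=1}^R\cE(F^j)+o(1).
\]
\end{itemize}
\end{theorem}
\begin{proof}
We keep the notation of the previous proof.

\medskip\noindent{\em Step 1: local convergence.}
Assume \eqref{f.prof} and use the variable $\xi=n(x-c)$. The functions $F_n$
are bounded in $BMO(\R)$ and have mean zero on $[0,1]$. Hence the integrals
$\int_\R|F_n|^q(1+|\xi|)^{-3/2}d\xi$ are bounded for each $q<\iy$. It follows
that $F_n\to F$ in $L^q_{\rm loc}$, and that $F_n*k\to F*k$ locally uniformly
whenever $|k(\xi)|\le C/(1+\xi^2)$.

In the variable $\xi$, the function $f-f^\flat$ equals $F_n-F_n*k$ with a
fixed Schwartz function $k$. Likewise $(f^\flat_\pm)'/n=F_n*k_\pm$, where
$k_\pm$ has the Fourier transform $i\zeta\,1_{\{\pm\zeta>0\}}\varphi(L\zeta)$
and is therefore $O(1/(1+\xi^2))$. By dominated convergence in \eqref{f.u}
and \eqref{f.check}, the functions $r$, $r_\pm'/n$, $\check r/n$ and
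$\psi'/n$ converge boundedly and locally uniformly. Consequently $K/n$
converges locally uniformly on $\R^2$, and $h$ converges in $L^q_{\rm loc}$.
Since $e^h$ is bounded in $L^{1+\delta}_{\rm loc}$, the function $v$
converges in $L^1_{\rm loc}$. All these limits depend only on $F$. The limits
of $r$, $h$ and $v$ vanish if $F=0$.

\medskip\noindent{\em Step 2: truncation.}
For $\Omega\subset\T$, define $R_n[\Omega]$ by \eqref{f.exact} with $r$, $h$
and $v$ multiplied by $1_\Omega$, while $\psi$, $K$ and $\check r$ are left
unchanged. For symmetric $\Omega$ define $R_n^\pm[\Omega]$ in the same way.
The upper bounds of Section \ref{sec:4} remain valid for these quantities.

Suppose that the sum of $b_m^3$ over the cells meeting the symmetric
difference of $\Omega$ and $\Omega'$ is at most $\eta^3\le1$. We claim that
for every $s_1\ge0$
\begin{equation}\label{f.trunc}
\big|R_n[\Omega]-R_n[\Omega']\big|\le
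C2^{-\delta s_1/2}+C(s_1)\,\eta^{1/2},
\end{equation}
and likewise for $R_n^\pm$. Indeed, by H\"older's inequality, $Z_1$, $Z_2$
and the first two terms of $Z_4$ change by at most $C\eta$. In $X$, in $Z_3$
and in the traces in $Z_4$, the parts with $s>s_1$ are
$O(2^{-\delta s_1/2})$ by \eqref{f.Xs}, \eqref{f.Z3} and \eqref{f.sym}. For
$s\le s_1$, each arc $I\in\cI_s$ contains at most $2^{s_1+1}$ cells, and in
each term of the difference one of the factors $h$, $v$ or $v-h$ is
restricted to the symmetric difference. The same estimates then give the
bound $C(s_1)\eta^{1/2}$. The claim follows from the Lipschitz continuity of
$\dett$.

Let $\Omega_D$ be the union of the arcs $\Omega_D^c=\{|x-c|\le D/n\}$ over
all the centers $c$. Let $\eta_D^3$ be the upper limit, as $n\to\iy$, of the
sum of $b_m^3$ over the cells not contained in $\Omega_D$. The upper limit of
the maximum of these $b_m$ tends to zero as $D\to\iy$. For otherwise there
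would be a sequence of cells, separated from all the centers, along which
$b_m$ does not tend to zero, contrary to Step 1 with $F=0$. Since
$\sum b_m^p\le C$ and $p<3$, we conclude that $\eta_D\to0$.

\medskip\noindent{\em Step 3: factorization.}
Fix $D$ and let $n\to\iy$. Two points of different arcs $\Omega_D^c$ form a
pair in $H_s$ with $s\to\iy$. By \eqref{f.Xs}, the truncated operator $X$
differs from the direct sum of its parts on the single arcs by $o(1)$ in
$\cC_3$. By \eqref{f.Z3}, $Z_3$ is additive over the arcs up to $o(1)$, while
$Z_1$ and $Z_2$ are exactly additive. Thus in case (a)
\[
R_n[\Omega_D]=\prod_jR_n[\Omega_D^{c_j}]+o(1).
\]
On each arc, by Step 1, the rescaled operator converges in the
Hilbert-Schmidt norm and $Z_1$, $Z_2$, $Z_3$ converge. So
$R_n[\Omega_D^{c_j}]$ has a limit $\cE_D(F^j)$ which depends only on $F^j$
and $D$. By \eqref{f.trunc} for the sets $\Omega_D^{c_j}$ and
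$\Omega_{D'}^{c_j}$, the limit $\cE(F^j)=\lim_{D\to\iy}\cE_D(F^j)$ exists.
Now \eqref{f.trunc} for the sets $\Omega_D$ and $\T$ proves (a).

In case (b) the same argument factors $R_n^\pm[\Omega_D]$ over the symmetric
sets $\Omega_D^0$, $\Omega_D^\pi$ and $\Omega_D^{c_j}\cup\Omega_D^{-c_j}$;
for $Z_4$ we use Step 5 of the previous proof. On a set of the last kind,
$Z_4\to0$, because the set meets $P_s$ only for $s\to\iy$ and because
$\sin nx/(n\sin x)\to0$ on it. There $Z_1+Z_2+Z_3$ is twice its value on
$\Omega_D^{c_j}$, up to $o(1)$. Also, up to $o(1)$ in $\cC_3$, the
restriction of $X$ to the even or the odd functions is unitarily equivalent
to the part of $X$ on $\Omega_D^{c_j}$. Hence this set contributes
$\cE_D(F^j)$.

By Step 1, $R_n^\pm[\Omega_D^0]$ converges to a number $\cE_D^\pm(F^0)$. The
functions in $V_n$ satisfy $u(-\pi-t)=\eps_nu(\pi-t)$. So near $\pi$ the
operator $J$ acts as $\eps_n$ times the reflection about $\pi$, and each term
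of $Z_4$ carries the same factor $\eps_n$. Therefore
$R_n^\pm[\Omega_D^\pi]=\cE_D^{\pm\eps_n}(F^\pi)+o(1)$. Letting $D\to\iy$ as
before, we obtain (b).
\end{proof}


\section{Asymptotics of determinants with infinitely many or merging
singularities}
\label{sec:6}

Let $\cF_p$ be the closure in $B_p$ of the space of Fisher-Hartwig exponents.
It contains $B_p^0$ and the series considered in the introduction. For a
function \eqref{f.FH} with distinct $\theta_j$, rescaling near each
$\theta_j$ gives
\begin{equation}\label{f.lp}
\lim_{t\to+0}\,t^{-1}\|f_\pm(\cdot+t)-f_\pm\|_p^p
=\gamma_p\sum_j|\al_j\pm\be_j|^p,
\end{equation}
where $\gamma_p=\frac1{2\pi}\int_\R|\log(\xi+1+i0)-\log(\xi+i0)|^p\,d\xi$ is
positive and finite. Regard the parameters as functions $\al_\theta$ and
$\be_\theta$ of $\theta\in\T$ which vanish away from the $\theta_j$. By
\eqref{f.lp}, the map $f\mapsto(\al_\theta,\be_\theta)_{\theta\in\T}$ extends
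to a bounded linear map from $\cF_p$ into $\ell^p(\T;\C^2)$. This defines the
{\em parameters} of any $f\in\cF_p$. For even $f$ we have
$\al_{-\theta}=\al_\theta$ and $\be_{-\theta}=-\be_\theta$.

From the expansion
\[
\log G(1+z)=\tfrac12(\log2\pi-1)z-\tfrac12(1+C_E)z^2+O(z^3)
\]
we see that $\log E(\al,\be)=O(|\al|^3+|\be|^3)$ near the origin. The
products below therefore converge absolutely and depend continuously on the
parameters in $\ell^3$.

\begin{theorem}\label{t.main}
Let $1<p\le3$ and $f\in\cF_p$. Assume that for all $\theta,\theta'\in\T$,
\begin{equation}\label{f.par2}
\Re\al_\theta>-\frac12,\qquad|\Re\be_\theta-\Re\be_{\theta'}|<1,\qquad
|\Re\be_\theta|<\frac12+\frac1{2p}.
\end{equation}
Then $e^f\in L^1(\T)$, and as $n\to\iy$,
\begin{equation}\label{f.main1}
D_n(e^f)=e^{nf_0+Q_n(f)}
\Big(\prod_{\theta\in\T}E(\al_\theta,\be_\theta)+o(1)\Big).
\end{equation}
If in addition $f$ is even, then
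\begin{equation}\label{f.main2}
\begin{split}
D_n^\pm(e^f)={}&e^{\frac12(nf_0+Q_n(f)\pm\Lambda_n(f))}\\
&\times\Big(E^\pm(\al_0)E^{\pm\eps_n}(\al_\pi)
\prod_{0<\theta<\pi}E(\al_\theta,\be_\theta)+o(1)\Big).
\end{split}
\end{equation}
The constants are nonzero unless $\al_\theta+\be_\theta=-1$ or
$\al_\theta-\be_\theta=-1$ for some $\theta$.
\end{theorem}
\begin{proof}
First let $f$ be a Fisher-Hartwig exponent. Decreasing $p$ weakens
\eqref{f.par2}, so for this case we may assume that $p<3$. By Lemma
\ref{l.FH}(a), the function $f$ and the functions $\ell_{\al_j,\be_j}$ belong
to a common set $\cU_p(\delta,M)$. The constant sequence $f$ is concentrated
at the points $\theta_j$. Its profile $F^j$ at $\theta_j$ is the profile of
$\ell_{\al_j,\be_j}$ at $0$.

Apply Theorem \ref{t.loc} to $\ell_{\al_j,\be_j}$ and compare with
Proposition \ref{p.pure}. This gives $\cE(F^j)=E(\al_j,\be_j)$ and, if
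$\be_j=0$, also $\cE^\pm(F^j)=E^\pm(\al_j)$. Theorem \ref{t.loc} applied to
$f$ now yields \eqref{f.main1} and \eqref{f.main2}.

In the general case choose Fisher-Hartwig exponents $f^{[l]}$ which converge
to $f$ in $B_p$, and take them even if $f$ is even. The parameters of $f$ lie
in $\ell^p$, so \eqref{f.par2} holds with a positive margin. For large $l$ it
holds for $f^{[l]}$ with half this margin. By Lemma \ref{l.FH}(a),
$f^{[l]}\in\cU_p(\delta,M_l)$ with $\delta$ independent of $l$. Lemma
\ref{l.open}, applied with one large $l$, shows that
$f\in\cU_p(\delta/2,M)$ for some $M$. In particular, $e^f\in L^1(\T)$.

Corollary \ref{c.bound}(a) gives
\[
\sup_n|R_n(f^{[l]})-R_n(f)|\le C\|f^{[l]}-f\|_{B_p}\to0,
\]
and the same for $R_n^\pm$. The constants belonging to $f^{[l]}$ converge to
those belonging to $f$, and both formulas follow. The last assertion holds
because the zeros of $G$ are the nonpositive integers and
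$\Re(\al_\theta\pm\be_\theta)>-3/2$.
\end{proof}

If all parameters vanish, we obtain $R_n(f)\to1$ for every complex
$f\in B_p^0$ with $p\le3$, and $R_n^\pm(f)\to1$ if $f$ is even. As
$H^{1/2}\subset B_2^0$, this includes the theorem of \cite{J}. For even $f$,
the conditions on the jumps reduce to $|\Re\be_\theta|<1/2$, which is the
condition in \cite{BE}.

We now let the positions of the singularities vary with $n$.

\begin{theorem}\label{t.merge}
Let $g\in C^\iy(\T)$, and let $\al_j,\be_j\in\C$, $1\le j\le R$, satisfy
\[
\sum_j\max\{0,-\Re\al_j\}<\frac12,\qquad\sum_j|\Re\be_j|<1 .
\]
For each $P\subset\{1,\dots,R\}$ and $\xi=(\xi_j)_{j\in P}\in\R^P$ the limit
\[
E_P(\xi)=\lim_{n\to\iy}
R_n\Big(\sum_{j\in P}\ell_{\al_j,\be_j}(\cdot-\xi_j/n)\Big)
\]
exists. It is positive if the $\al_j$ are real and the $\be_j$ are purely
imaginary.

Let $f^{(n)}$ be the function \eqref{f.FH} with $\theta_j=\theta_j(n)$.
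Suppose that $\{1,\dots,R\}$ is partitioned into sets $P$, that the centers
$c_P(n)$ are pairwise separated, and that $n(\theta_j-c_P)\to\xi_j$ for
$j\in P$. Then
\[
R_n(f^{(n)})\to\prod_PE_P\big((\xi_j)_{j\in P}\big).
\]
\end{theorem}
\begin{proof}
By Lemma \ref{l.FH}(b), all the functions involved lie in one set
$\cU_p(\delta,M)$ with $p<3$. The sequence $f^{(n)}$ is concentrated at the
$c_P$, and the sequence defining $E_P$ is concentrated at $0$. In both cases
the profile is, up to its normalizing constant,
\[
t\mapsto\sum_{j\in P}\big((\al_j+\be_j)\log(-i(t-\xi_j))
+(\al_j-\be_j)\log(i(t-\xi_j))\big).
\]
Apply Theorem \ref{t.loc}(a) to each sequence. Positivity follows from
Theorem \ref{t.bound}.
\end{proof}

Every sequence of positions has a subsequence of this form, so the theorem
describes all merging regimes. Theorem \ref{t.loc}(b) gives the counterpart
for $D_n^\pm$, with the same factors $E_P$ for clusters away from $0$ and
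$\pi$.


\section{Asymptotics of determinants with functions of bounded variation, and
sharpness of the conditions}
\label{sec:7}

A function $u$ on $\T$ has bounded $q$-variation if the sums
$\sum_j|u(x_{j+1})-u(x_j)|^q$ over all partitions of $\T$ are bounded. Such a
function has one-sided limits everywhere, and its jumps are $q$-summable.

\begin{theorem}\label{t.var}
Let $1\le q<3$, let $u$ and $w$ have bounded $q$-variation, and let
$f=f_0+u_++w_-$. Define
\[
\al_\theta+\be_\theta=\frac{u(\theta-0)-u(\theta+0)}{2\pi i},\qquad
\al_\theta-\be_\theta=\frac{w(\theta+0)-w(\theta-0)}{2\pi i},
\]
and assume \eqref{f.par2} with $q$ in place of $p$. Then \eqref{f.main1}
holds, and so does \eqref{f.main2} if $f$ is even.

In particular, let $f$ itself have bounded $q$-variation, and let the numbers
$\be_\theta=(f(\theta-0)-f(\theta+0))/2\pi i$ satisfy these conditions. Then
\[
D_n(e^f)\sim e^{nf_0+Q_n(f)}\prod_{\theta\in\T}
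G(1+\be_\theta)G(1-\be_\theta)e^{(1+C_E)\be_\theta^2}.
\]
\end{theorem}
\begin{proof}
The inequalities hold with a positive margin. Hence, after increasing $q$
slightly, we may assume that $q>1$ and that \eqref{f.par2} holds for some
$p\in(q,3)$.

The function $\ell_{0,1}(x)=i(x-\pi)$, $0<x<2\pi$, has the jump $-2\pi i$ at
$0$. Given $\eps>0$, subtract from $u$ multiples of translates of
$\ell_{0,1}$ so as to remove the finitely many jumps of modulus greater than
$\eps$. Call the result $u^\eps$. Then
\begin{gather*}
\limsup_{t\to+0}\|u^\eps(\cdot+t)-u^\eps\|_\iy\le\eps,\\
\limsup_{t\to+0}\,t^{-1}\|u^\eps(\cdot+t)-u^\eps\|_q^q\le C,
\end{gather*}
with $C$ independent of $\eps$. The second bound holds for $u$ by averaging
over partitions with step $t$, and it holds for the subtracted function by
\eqref{f.lp}. It follows that
\[
\limsup_{t\to+0}\,t^{-1}\|u^\eps(\cdot+t)-u^\eps\|_p^p\le C\eps^{p-q}.
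\]
By \eqref{f.dist}, $u$ belongs to $\cF_p$ and its parameters are given by its
jumps. The same is true of $w$. The maps $f\mapsto f_\pm$ are bounded on
$B_p$ and preserve Fisher-Hartwig exponents. Thus $f\in\cF_p$ has the stated
parameters, and Theorem \ref{t.main} applies.
\end{proof}

For $q=1$ this covers all functions
\[
f(x)=\int\log(1-e^{i(x-\theta)})\,d\mu_1(\theta)
+\int\log(1-e^{i(\theta-x)})\,d\mu_2(\theta)
\]
with finite complex measures $\mu_1$ and $\mu_2$. Only the atoms of the
measures enter the conditions and the constant.

We finish by showing that the restrictions involving $p$ are needed. The
first example concerns the condition $p\le3$. As in Onsager's problem for the
Euler equations \cite{CET}, the threshold comes from a trilinear form.

\begin{proposition}\label{p.third}
Let $w_s(x)=\sum_{j\ge0}2^{-js}(e^{i2^jx}+e^{-i2^jx})$, $0<s<1$. This
function is H\"older of order $s$ and belongs to $B_p^0$ for every $p>1/s$.
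\begin{itemize}
\item[(a)] The set of all $t\in\C$ with $R_n(tw_{1/3})\to1$ has no finite
accumulation point.
\item[(b)] If $s<1/3$, then the functions $R_n(tw_s)$ are not uniformly
bounded in any neighborhood of $t=0$.
\end{itemize}
Hence Theorems \ref{t.bound} and \ref{t.main} are false for every $p>3$.
\end{proposition}
\begin{proof}
The third derivative of $R_n(tf)$ at $t=0$ is
\[
\tr\big(T_n(f^3)-3T_n(f^2)T_n(f)+2T_n(f)^3\big).
\]
For $f=w_s$, the only triples of frequencies with sum zero are the six
arrangements of $\pm(k,k,-2k)$ with $k=2^j$. The average weight of such a
triple in this trace is
\[
n-2\max\{0,n-k\}+\max\{0,n-2k\}.
\]
This number is nonnegative, and it equals $n$ for $k\ge n$. The derivative is
therefore at least $6n\sum_{2^j\ge n}2^{-3js-s}\ge cn^{1-3s}$ with $c>0$.
Part (b) follows from Cauchy's estimates.

The function $w_{1/3}$ lies in $B_3$, and $(w_{1/3})_\pm$ are bounded. By
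Theorem \ref{t.bound}, the entire functions $R_n(tw_{1/3})$ are locally
uniformly bounded. If (a) were false, then by Vitali's theorem they would
converge locally uniformly to $1$. Their third derivatives at $0$ would then
tend to zero, which is not the case.
\end{proof}

The second example concerns the last condition in \eqref{f.par2}.

\begin{proposition}\label{p.beta}
Let $1<p\le3$ and $\frac12+\frac1{2p}<\be<1$. Then there is $g\in B_p^0$ for
which the sequence $R_n(\ell_{0,\be}+g)$ is unbounded. For $p=2$ one can take
$g\in H^{1/2}$.
\end{proposition}
\begin{proof}
The function $a=e^{\ell_{0,\be}}$ has the Fourier coefficients
$\sin\pi\be/(\pi(\be-j))$. So $T_n(a)$ is a multiple of the Cauchy matrix
$\big(1/(\be+k-j)\big)$. The derivative of $\log D_n(a\exp(te^{-inx}))$ at
$t=0$ is a sum of $n$ quotients of Cauchy determinants, in the $k$th of which
$\be+k$ is replaced by $\be+k-n$. By Cauchy's formula it equals
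\[
-\frac\be n\sum_{k=0}^{n-1}\ \prod_{\substack{0\le j<n\\ j\ne k}}
\Big(1+\frac\be{k-j}\Big)\prod_{0\le j<n}\Big(1-\frac\be{n+j-k}\Big)^{-1}.
\]
All terms of the sum are positive, and the term with $k=n-1$ is of order
$n^{2\be}$. The corresponding derivative of $Q_n$ is $-\be$, and
$R_n(\ell_{0,\be})\to E(0,\be)\ne0$. Hence, for large $n$,
\begin{equation}\label{f.low}
\Big|\frac d{dt}R_n(\ell_{0,\be}+te^{-inx})\big|_{t=0}\Big|\ge cn^{2\be-1}.
\end{equation}

Let $Y=B_p^0$, or $Y=H^{1/2}$ if $p=2$. The trigonometric polynomials are
dense in $Y$, and $\|e^{-inx}\|_Y\le Cn^{1/p}$. By this density and the
John-Nirenberg inequality, each function $g\mapsto R_n(\ell_{0,\be}+g)$ is
holomorphic on $Y$. Suppose that these functions are bounded at every point.
By Baire's theorem they are then uniformly bounded on a ball whose center
$g^*$ is a trigonometric polynomial. The entire functions
\[
\Psi_n(z)=\frac d{dt}R_n(\ell_{0,\be}+zg^*+te^{-inx})\big|_{t=0}
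\]
thus satisfy $|\Psi_n(z)|\le Cn^{1/p}$ on some disk $|z-1|\le\varrho<1$.

Now take any $p_1>1$ with $1/p_1>2\be-1$. By Lemma \ref{l.FH}(a), the
functions $\ell_{0,\be}+zg^*$ with $|z-1|\le2$ lie in one set
$\cU_{p_1}(\delta,M)$. Corollary \ref{c.bound}(a) gives
$|\Psi_n(z)|\le Cn^{1/p_1}$ on this disk. By the three circles theorem,
\[
|\Psi_n(0)|\le Cn^{\tau/p+(1-\tau)/p_1},
\]
where $\tau\in(0,1)$ depends only on $\varrho$. Since $1/p<2\be-1$, the
exponent is less than $2\be-1$ when $1/p_1$ is close to $2\be-1$. This
contradicts \eqref{f.low}.
\end{proof}

Proposition \ref{p.third} shows that beyond $B_3$ further cumulants have to
be removed. We expect that finitely many suffice in each space $B_p$, but we
have not proved this.

\begin{conjecture}
Let $p>3$ be an integer and let $f\in B_p$ be real and bounded. Then
\[
\log D_n(e^f)-\sum_{m=1}^{p-1}C_m^{(n)}(f)
\]
is bounded as $n\to\iy$. If $f\in B_p^0$, then it tends to zero.
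\end{conjecture}

For $p=3$ these two statements are contained in Theorems \ref{t.bound} and
\ref{t.main}.


\end{document}
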